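# Ergodic eigenvectors for the Anderson model on random regular graphs and for Erdős–Rényi graphs of constant degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the adjacency matrix of a random graph of bounded average degree, plus an i.i.d. potential. We prove that absolutely continuous spectrum on the limiting tree produces eigenvectors with entries of order $n^{-1/2}$, spread over a positive fraction of the $n$ vertices. The disorder need not be small. For the Anderson model on random regular graphs, this rules out the proposed phase in which typical extended states occupy $n^D$ sites with $D<1$. It also shows that most eigenvectors of $G(n,c/n)$ are spread over order $n$ vertices when $c$ is a large constant. The main tool is a disordered analogue of Elon's uniqueness theorem for Gaussian waves. It yields a local law at every scale $\eta\gg1/n$.

## 1. The problem and previous results

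The Anderson model on the infinite regular tree has an extended phase, that is, absolutely continuous (a.c.) spectrum [K, AW, AL]. So does the adjacency operator of a Poisson Galton–Watson tree of large mean degree [AB]. Do the corresponding eigenvectors of the finite random graphs occupy a positive fraction of the vertices? Eigenvectors that do are called *ergodic*.

The question has been disputed in physics. Ergodicity was predicted in [FM, TMS]. The papers [DAKS, KAI] predicted instead a non-ergodic extended phase on random regular graphs, with eigenvectors living on $n^D$ sites, $D<1$.

The best rigorous results I know are the following.

* **Anderson model on random regular graphs.** Geisinger [Ge] controls spectral windows of width about $1/\log n$ and obtains weak delocalization. Anantharaman and Sabri [AS] prove quantum ergodicity at weak disorder. Their test functions do not depend on the eigenvector, so each eigenvector could still live on its own set of $o(n)$ sites. Liu and Lopatto [LL] establish a mobility edge at large degree, with delocalization defined by averaging over order $n$ eigenvectors.
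* **Erdős–Rényi graphs.** Alt, Ducatez and Knowles [ADK] prove delocalization for mean degrees down to order $\sqrt{\log n}$. At constant mean degree, Arras and Bordenave [AB] prove that the limiting tree has a.c. spectrum. Such information was known to give only weak forms of delocalization on finite graphs (see [B]).
* **Regular graphs without disorder.** Here one has local laws and complete delocalization [BHY, HY], Gaussian wave limits [BS, HHW], and bulk universality [HHW]. In this case the Green function of the tree is deterministic and explicit. With disorder, it solves a distributional equation [ACAT] whose solution is not explicit.

Elon [E] constructed a Gaussian eigenfunction on the regular tree with covariance proportional to $\operatorname{Im}(A-E-i0)^{-1}$. He showed that it is Markov across edges and that invariance determines it uniquely. We prove a uniqueness theorem of this kind for disordered trees. It replaces the quantitative stability estimate that local laws normally require.

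## 2. Results

### The model

For each $n$ take degrees $d_1,\dots,d_n$ with even sum $\ell$, and let $n_k=\#\{x:d_x=k\}$. Assume
$$n_k/n\to p_k\ \text{ for all }k,\qquad \sum_xd_x^2=O(n),\qquad p_k>0\ \text{ for some }k\ge3. \tag{1}$$
Then $\ell/n\to\bar d=\sum_k kp_k$. Put $\hat p_k=(k+1)p_{k+1}/\bar d$.

The graph $\mathcal G_n$ may be the configuration model with these degrees or the uniform simple graph with these degrees. It may also be $G(n,c/n)$, in which case $p$ is Poisson$(c)$. Let
$$H=A+\operatorname{diag}(V_x),\qquad G(z)=(H-z)^{-1}.$$
The $V_x$ are i.i.d., independent of the graph, with an **arbitrary** law $\nu$ on $\mathbb R$. The case $V=0$ is allowed.

The local limit is the tree $\mathcal T$ whose root $o$ has offspring law $p$ and whose other vertices have offspring law $\hat p$. It carries the corresponding operator $H_{\mathcal T}$, with resolvent $G^{\mathcal T}$ and spectral measure $\tau_o$ at the root. Define
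$$\sigma=\mathbb E\,\tau_o,\qquad \sigma_{\rm ac}=\mathbb E\,\tau_o^{\rm ac}=\rho(E)\,dE,\qquad \rho(E)=\tfrac1\pi\,\mathbb E\operatorname{Im}G^{\mathcal T}_{oo}(E+i0).$$
The *extended phase* is $\mathcal A=\{E:\rho(E)>0\}$, defined up to a null set.

For a real unit vector $\psi$, and a real orthonormal eigenbasis $(\lambda_k,\psi_k)$ of $H$, put
$$w_M(\psi)=\sum_x\psi(x)^2\,\mathbf 1\{\psi(x)^2\le M/n\},\qquad \sigma_{n,M}(I)=\frac1n\sum_{k:\,\lambda_k\in I}w_M(\psi_k).$$
Every vertex set $U$, even one chosen after seeing $\psi$, satisfies
$$\sum_{x\in U}\psi(x)^2\le1-w_M(\psi)+M|U|/n. \tag{2}$$
Thus $w_M(\psi)\approx1$ for a constant $M$ says that $\psi$ is ergodic.

### Eigenvectors

**Theorem 1.** Let $I\subset\mathbb R$ be an interval.

(a) For every $\varepsilon>0$ there is $M<\infty$ such that, for all large $n$, with probability at least $1-\varepsilon$, every orthonormal eigenbasis satisfies
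$$\sigma_{n,M}(I)\ge\sigma_{\rm ac}(I)-\varepsilon .$$

(b) If $\nu$ has a bounded density, this is sharp: $\limsup_n\mathbb E\,\sigma_{n,M}(I)\le\sigma_{\rm ac}(I)$ for every $M$.

**Corollary A (ergodicity throughout the extended phase).** Let $\mathcal G_n$ be a random $d$-regular graph, with $d\ge3$ fixed. Assume one of the following:

* $\nu$ has a bounded density, and the interval $I$ is contained in $\mathcal A$ up to a null set;
* $\nu$ is arbitrary, and $H_{\mathcal T}$ almost surely has purely a.c. spectrum in the closed interval $I$.

Let $M_n\to\infty$ arbitrarily slowly. With probability tending to one, all but $o(n)$ of the eigenvectors with $\lambda_k\in I$ satisfy $w_{M_n}(\psi_k)=1-o(1)$.

The entropy $-\sum_x\psi(x)^2\log\psi(x)^2$ is at least $w_M(\psi)\log(n/M)$. Taking $M_n=n^{o(1)}$ shows that these eigenvectors have entropy $(1-o(1))\log n$. That is, their fractal dimension $D_1$ equals $1$.

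**Corollary B (constant-degree Erdős–Rényi graphs).** For every $\varepsilon\in(0,1)$ there is $c_0$ such that, for each fixed $c\ge c_0$, there is $M$ with the following property. For large $n$, with probability at least $1-\varepsilon$, every orthonormal eigenbasis of the adjacency matrix of $G(n,c/n)$ contains at least $(1-\varepsilon)n$ vectors with $w_M\ge1-\varepsilon$.

By (2), such a vector needs at least $\varepsilon n/M$ vertices to carry mass $2\varepsilon$.

### The local law

Let $\mathbf B_r(x,z)$ be the ball of radius $r$ rooted at $x$, decorated with its potentials and with all entries of $G(z)$ between its vertices. Define $\mathbf B_r^{\mathcal T}(z)$ in the same way at the root of $\mathcal T$.

**Theorem 2.** Let $B\subset\mathcal A$ be a bounded Borel set of positive measure. Let $E$ be uniform on $B$ and independent of everything else. Suppose $\eta_n\to0$ and $n\eta_n\to\infty$. Then for every $r$ and every bounded continuous function $F$ of decorated rooted balls,
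$$\frac1n\sum_xF\big(\mathbf B_r(x,E+i\eta_n)\big)-\mathbb E\big[F\big(\mathbf B^{\mathcal T}_r(E+i0)\big)\,\big|\,E\big]\longrightarrow0\quad\text{in probability.}$$

The conclusion fails if $n\eta_n\to0$; see Section 7.

Theorem 2 also gives a Gaussian wave limit. For independent standard Gaussians $\xi_k$, the field
$$\sum_k\xi_k\Big(\frac{\eta_n}{(\lambda_k-E)^2+\eta_n^2}\Big)^{1/2}\psi_k$$
has covariance $\operatorname{Im}G(E+i\eta_n)$. It therefore converges locally in law to the Gaussian eigenfunction of $H_{\mathcal T}$ with covariance $\operatorname{Im}G^{\mathcal T}(E+i0)$, which is Elon's wave for the disordered tree. The width of the window, measured in level spacings, may diverge arbitrarily slowly.

**Scope.** These results concern most eigenvectors and Lebesgue-typical energies. I do not prove sup-norm or $\ell^4$ bounds, Gaussianity of a single eigenvector, or GOE statistics.

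## 3. Standard facts and reductions

Write $\mathbb H=\{\operatorname{Im}z>0\}$ and $\overline{\mathbb H}=\mathbb H\cup\mathbb R$. Weak convergence of laws on $\overline{\mathbb H}$ is metrized by
$$W(\mu,\mu')=\inf\mathbb E\min(1,|a-a'|),$$
where the infimum is over couplings.

The configuration model is a uniform perfect matching of the $\ell$ half-edges. Let $v(h)$ be the vertex of the half-edge $h$. A pair $\{h,h'\}$ contributes $|v(h)\rangle\langle v(h')|+|v(h')\rangle\langle v(h)|$ to $A$. Let $g_h(z)$ be the diagonal resolvent entry at $v(h)$ after deleting the edge containing $h$, and put
$$\mu_{n,z}=\frac1\ell\sum_h\delta_{g_h(z)}.$$
Let $\Gamma(z)$ be the root Green function of the Galton–Watson tree with offspring law $\hat p$ and i.i.d. potential. Let $\gamma_z$ be its law.

**(F1) Local convergence** (see [BL] and [AB, §2]). The tree operators are almost surely essentially self-adjoint on finitely supported vectors. The graph with its potential converges locally in probability to $\mathcal T$. Consequently:

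* for fixed $z\in\mathbb H$, $\mu_{n,z}\to\gamma_z$ in probability;
* the spectral measure at a uniform vertex converges in law to $\tau_o$;
* $\sigma_n=\frac1n\sum_k\delta_{\lambda_k}\to\sigma$ weakly in probability.

**(F2) Boundary values.** For almost every $E$, almost surely, $\Gamma(E+i0)$ and all $G^{\mathcal T}_{xy}(E+i0)$ exist and are finite. We remove the exceptional energies from $\mathcal A$, and write $\gamma_E$ for the law of $\Gamma(E+i0)$. Since $G^{\mathcal T}_{oo}=(V_o-z-\sum_i\Gamma_i)^{-1}$, we have $\gamma_E(\mathbb H)>0$ for $E\in\mathcal A$.

**(F3) Maximal inequality.** For every finite complex measure $\tau$ on $\mathbb R$,
$$\operatorname{Leb}\Big\{E:\ \sup_{\eta>0}\Big|\int\frac{\tau(d\lambda)}{\lambda-E-i\eta}\Big|>t\Big\}\le\frac{C\|\tau\|}{t}.$$
This is the classical weak-type bound for the maximal Poisson and conjugate Poisson integrals [Ga, Chapters I and III]. It applies to any resolvent entry of any Hermitian matrix, with $\|\tau\|\le1$.

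**Reduction.** It suffices to prove Theorem 2 for the configuration model. Under (1), that model is simple with probability bounded away from zero [J], so convergence in probability passes to uniform simple graphs. Given its degrees, $G(n,c/n)$ is a uniform simple graph. Its degrees satisfy (1) almost surely along a further subsequence of any subsequence, so the result passes to $G(n,c/n)$ too.

## 4. Uniqueness of the invariant wave

Let $\mu$ be a law on $\overline{\mathbb H}$ and let $z\in\overline{\mathbb H}$. Define $T_{k,z}\mu$ to be the law on $\overline{\mathbb H}\cup\{\infty\}$ of
$$\frac1{V-z-a_1-\dots-a_k},$$
where $V\sim\nu$ and $a_i\sim\mu$ are independent. A *solution at* $E\in\mathbb R$ is a law $\mu$ on $\overline{\mathbb H}$ such that
$$\mu=\sum_k\hat p_k\,T_{k,E}\,\mu. \tag{3}$$
It is *non-real* if $\mu(\mathbb H)>0$. Its *wave variance* is
$$\mathcal V_E(\mu)=\sum_kkp_k\int\operatorname{Im}w\;dT_{k,E}\mu(w),\qquad\text{with }\operatorname{Im}\infty:=0 .$$

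To explain the name, use independent samples of $\mu$ as boundary conditions on a finite piece of the tree. The imaginary part of the resulting Green function is the covariance of a Gaussian wave, as in [E], and $\mathcal V_E$ is its degree-weighted mean variance.

**Theorem 3.** For every $E\in\mathbb R$ there is at most one non-real solution with finite wave variance.

Elon derives uniqueness by averaging over spheres. That symmetry is lost here, and we use invariance under reversing an edge instead. The two elementary inequalities in Step 3 also underlie the weak-disorder contraction arguments of [FHS, KLW]. Edge reversal forces them to be equalities at any disorder strength.

**Proof.** Let $\mu,\mu'$ be two such solutions. Their couplings form a convex, weakly compact set. Apply the recursion (3) to pairs $(a_i,a_i')$, with the same $k$ and $V$ in both coordinates. This maps the set of couplings continuously into itself. By the Schauder–Tychonoff theorem it has a fixed point $\kappa$. We show that $a=a'$ holds $\kappa$-almost surely.

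*Step 1: real values agree.* Let $\varphi(t)=\sum_k\hat p_kt^k$, which is strictly convex by (1). An output of the recursion is real exactly when all its inputs are real. Hence $\mu(\mathbb R)$ and $\mu'(\mathbb R)$ are fixed points of $\varphi$ in $[0,1)$. By strict convexity they have a common value $\theta$, and $\varphi(t)>t$ for $0\le t<\theta$.

The number $\theta'=\kappa\{a=a'\in\mathbb R\}$ satisfies $\varphi(\theta')\le\theta'\le\theta$, so $\theta'=\theta$. Thus, almost surely, either $a=a'\in\mathbb R$ or both $a$ and $a'$ lie in $\mathbb H$.

*Step 2: an integrable function on edges.* For pairs $\alpha=(a,a')$ and $\beta=(b,b')$ in $\mathbb H^2$, set
$$\Phi(\alpha,\beta)=\frac{\sqrt{\operatorname{Im}a\,\operatorname{Im}a'}\;|b-b'|}{|1-ab|\,|1-a'b'|}.$$
Set $\Phi=0$ if either pair is real. The denominator does not vanish, because a product of two points of $\mathbb H$ is never a positive real number.

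Take independent $D\sim p$, $V\sim\nu$ and $\alpha_i=(a_i,a_i')\sim\kappa$. Put
$$g=\Big(V-E-\sum_{j\le D}a_j\Big)^{-1},\qquad b_i=\Big(V-E-\sum_{j\le D,\,j\ne i}a_j\Big)^{-1}.$$
Define $g'$ and $b_i'$ likewise, and let $\beta_i=(b_i,b_i')$. Size-biasing and the fixed point property give, for every measurable $f\ge0$,
$$\mathbb E\sum_{i\le D}f(\alpha_i,\beta_i)=\bar d\iint f\,d\kappa\,d\kappa. \tag{4}$$

When $a_i,b_i\in\mathbb H$ we have $g=b_i/(1-a_ib_i)$, and so
$$\operatorname{Im}g=\frac{\operatorname{Im}b_i+|b_i|^2\operatorname{Im}a_i}{|1-a_ib_i|^2}.$$
Exchanging $a$ and $b$ in one term, and then using (4), gives
$$\iint_{\mathbb H^2}\frac{(1+|b|^2)\operatorname{Im}a}{|1-ab|^2}\,d\mu\,d\mu=\iint_{\mathbb H^2}\frac{\operatorname{Im}b+|b|^2\operatorname{Im}a}{|1-ab|^2}\,d\mu\,d\mu\le\frac{\mathcal V_E(\mu)}{\bar d}<\infty.$$
The same holds for $\mu'$. Since $|b-b'|^2\le(1+|b|^2)(1+|b'|^2)$, Cauchy–Schwarz shows that $\iint\Phi\,d\kappa\,d\kappa<\infty$.

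The right side of (4) is unchanged when the two arguments of $f$ are exchanged. Therefore
$$\mathbb E\sum_{i\le D}\Phi(\alpha_i,\beta_i)=\mathbb E\sum_{i\le D}\Phi(\beta_i,\alpha_i)<\infty. \tag{5}$$

*Step 3: a pointwise inequality.* If all the $\alpha_i$ are real, both sums in (5) vanish. Otherwise $g$ and $g'$ are finite and nonzero. Put
$$s_i=\sqrt{\operatorname{Im}a_i\operatorname{Im}a_i'},\qquad\Delta_i=a_i-a_i'.$$
The definitions give
$$1-a_ib_i=\frac{b_i}g,\qquad\operatorname{Im}b_i=|b_i|^2\sum_{j\ne i}\operatorname{Im}a_j,\qquad b_i-b_i'=b_ib_i'\sum_{j\ne i}\Delta_j. \tag{6}$$
It follows that
$$\Phi(\alpha_i,\beta_i)=|gg'|\,s_i\Big|\sum_{j\ne i}\Delta_j\Big|,$$
$$\Phi(\beta_i,\alpha_i)=|gg'|\,|\Delta_i|\Big(\sum_{j\ne i}\operatorname{Im}a_j\Big)^{1/2}\Big(\sum_{j\ne i}\operatorname{Im}a_j'\Big)^{1/2}.$$
By Step 1, these formulas remain true when $\alpha_i$ or $\beta_i$ is real, since both sides are then zero. The triangle inequality and Cauchy–Schwarz give, respectively,
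$$\sum_i\Phi(\alpha_i,\beta_i)\ \le\ |gg'|\sum_{i\ne j}s_i|\Delta_j|\ \le\ \sum_i\Phi(\beta_i,\alpha_i).$$
By (5), both inequalities are almost surely equalities.

*Step 4: the equality case.* Choose $k\ge3$ with $p_k>0$. The event $\{D=k,\ s_1>0\}$ has positive probability and is independent of $\Delta_2,\dots,\Delta_k$. On this event,
$$|\Delta_2+\dots+\Delta_k|=|\Delta_2|+\dots+|\Delta_k|.$$
Hence $\Delta_2\overline{\Delta_3}\in[0,\infty)$ almost surely. These two variables are i.i.d., so by Fubini there is a deterministic $\omega$ with $|\omega|=1$ such that
$$a-a'\in\omega[0,\infty)\qquad\kappa\text{-almost surely.}$$

By (4), the differences $b_i-b_i'$ lie on the same ray. If one of them were nonzero, the last identity in (6) would force $b_ib_i'>0$. But Step 1 would also give $b_i,b_i'\in\mathbb H$, which is incompatible with $b_ib_i'>0$. So $b_i=b_i'$ almost surely, and (4) gives $\kappa\{a=a'\}=1$. ∎

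## 5. The cavity equation above the level spacing

In this section $E$ is uniform on $B$ and $z=E+i\eta$, with $1/n\le\eta\le1$. Put $K=n\eta$.

Call a random variable $X$ *negligible* if
$$\mathbb E\min(1,|X|)\le CK^{-c},$$
with $C,c>0$ independent of $\eta$ and of all large $n$. Call $Y$ *tame* if $\mathbb P(|Y|>t)\le C/t$ for all $t>0$. We use three rules.

* By (F3), every resolvent entry is tame, provided that the matrix and the indices are independent of $E$.
* A negligible variable times a tame one is negligible. Indeed, for $t\ge1$,
$$\mathbb E\min(1,|XY|)\le C/t+t\,\mathbb E\min(1,|X|).$$
* Events of probability $O(1/n)$ may be ignored, since $K\le n$.

The next lemma uses local resampling, in the spirit of [BHY, HY].

Fix $L$. Let $S$ be a set of at most $L$ vertices with total degree at most $L$. Let $\mathfrak m$ be a partial matching of the half-edges of $S$, and let $h_1,\dots,h_k$ be the half-edges of $S$ that it leaves unmatched. Write $H_S$ for the restriction of $H$ to $S$.

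**Lemma 4.** Condition on the event that $\mathfrak m$ is exactly the set of pairs inside $S$. On an extension of the probability space there are a $\sigma$-field $\mathcal F$, a random law $\mu^\circ$, and variables $a_1,\dots,a_k$ with the following properties.

(a) $E$ and $\mu^\circ$ are $\mathcal F$-measurable. Given $\mathcal F$, the variables $(V_x)_{x\in S}$ and $a_1,\dots,a_k$ are independent, with laws $\nu$ and $\mu^\circ$ respectively.

(b) $W(\mu^\circ,\mu_{n,z})$ is negligible.

(c) For $J\subset\{1,\dots,k\}$, let $G^J$ be the resolvent after deleting the edges at $h_i$, $i\in J$. Then the entries of $G^J|_{S\times S}-Q^J$ are negligible, where
$$Q^J=\Big(H_S-z-\sum_{i\notin J}a_i\,|v(h_i)\rangle\langle v(h_i)|\Big)^{-1}.$$

For fixed $L$, the constants are uniform in $S$ and $\mathfrak m$.

**Proof.** *Construction.* An *exterior* consists of an ordered list $t_1,\dots,t_k$ of distinct half-edges outside $S$, together with a perfect matching of the other half-edges outside $S$. Here $t_i$ is the partner of $h_i$. Under our conditioning, the exterior is uniform.

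Sample a uniform exterior $X^\circ$. Let $H^\circ$ be its operator on the complement of $S$, with resolvent $G^\circ$. Let $\mathcal F$ be generated by $E$, $X^\circ$ and the potentials outside $S$.

Choose $u_0,u_1,\dots,u_k$ independently and uniformly among the half-edges in the matching of $X^\circ$. Let $u_i'$ be the partner of $u_i$, and put
$$e_i=\{u_i,u_i'\},\qquad x_i=v(u_i),\qquad x_i'=v(u_i').$$

If $e_1,\dots,e_k$ are distinct, form a new exterior $X$ as follows: for $1\le i\le k$, make $u_i$ the partner of $h_i$, and pair $t_i$ with $u_i'$. Otherwise put $X=X^\circ$. This procedure commutes with permutations of the half-edges outside $S$, and these act transitively on exteriors. So $X$ is uniform. We build $\mathcal G_n$ from $X$ and $\mathfrak m$. From now on we ignore the event, of probability $O(1/n)$, that two of $e_0,\dots,e_k$ coincide.

Let $H^i$ be $H^\circ$ with $e_i$ deleted, and let $R^i$ be its resolvent. Define $a_i=R^i_{x_ix_i}$ for $0\le i\le k$. Let $\mu^\circ$ be their common conditional law given $\mathcal F$. Then (a) holds.

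*Off-diagonal entries.* For $0\le i\le k$, let $Y_i$ be the list consisting of $v(t_1),\dots,v(t_k)$ and of all $x_j,x_j'$ with $1\le j\le k$, $j\ne i$.

Take $y$ in this list. Given $\mathcal F$ and $y$, each of $x_i$ and $x_i'$ equals a given vertex $x$ with probability at most $d_x/(\ell-2L)$. Use Cauchy–Schwarz, (1), and the Ward identity $\sum_x|G^\circ_{xy}|^2=\operatorname{Im}G^\circ_{yy}/\eta$. They give
$$\mathbb E\big[\,|G^\circ_{x_iy}|+|G^\circ_{x_i'y}|\ \big|\ \mathcal F,y\big]\le C\big(\operatorname{Im}G^\circ_{yy}/K\big)^{1/2}.$$
Integrating over $E$ gives $\mathbb E\operatorname{Im}G^\circ_{yy}\le\pi/\operatorname{Leb}(B)$. So both entries are negligible. The resolvent identity
$$R^i_{x_iy}=G^\circ_{x_iy}+R^i_{x_ix_i}G^\circ_{x_i'y}+R^i_{x_ix_i'}G^\circ_{x_iy}$$
now shows that
$$R^i_{x_iy}\ \text{ is negligible for }y\in Y_i. \tag{7}$$

Let $i\ge1$. After $e_i$ is deleted, the $k+2$ free half-edges $t_1,\dots,t_k,u_i,u_i'$ are in uniformly random order given the remaining matching. The resolvent $R^i$ does not depend on this order. So $R^i_{x_ix_i'}$ has the same law as $R^i_{x_iv(t_1)}$, and
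$$R^i_{x_ix_i'}\ \text{ is negligible for }1\le i\le k. \tag{8}$$

*Proof of (c).* Let $H^{\rm out}$ be the operator of $X$ on the complement of $S$, with resolvent $G^{\rm out}$. For $i\ge1$, the difference $H^{\rm out}-H^i$ is a sum of $O(k)$ terms $\pm|y\rangle\langle y'|$ with $y,y'\in Y_i\cup\{x_i'\}$. Apply
$$G^{\rm out}=R^i-R^i(H^{\rm out}-H^i)G^{\rm out}$$
together with (7) and (8). This gives
$$G^{\rm out}_{x_ix_j}=\delta_{ij}a_i+\text{negligible},\qquad1\le i,j\le k. \tag{9}$$
Schur's formula reads
$$G^J|_{S\times S}=\Big(H_S-z-\sum_{i,j\notin J}G^{\rm out}_{x_ix_j}\,|v(h_i)\rangle\langle v(h_j)|\Big)^{-1}.$$

The entries of $G^J$ are tame. So are those of $Q^J$, because $Q^J$ is also a block of a resolvent: for each $i\notin J$, attach a separate copy of $H^i$ to $S$ by an edge from $v(h_i)$ to $x_i$. Now (9) and the identity $P^{-1}-N^{-1}=P^{-1}(N-P)N^{-1}$ prove (c).

*Proof of (b).* The operator $H$ with $e_0$ deleted differs from $H^0\oplus H_S$ by $O(k)$ terms $\pm|y\rangle\langle y'|$ with $y,y'\in Y_0\cup S$. The $(x_0,y)$ entry of the resolvent of $H^0\oplus H_S$ is zero for $y\in S$, and negligible for $y\in Y_0$ by (7). Hence $g_{u_0}-a_0$ is negligible.

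Condition on everything except $u_0$. Then $a_0$ has law $\mu^\circ$, and the law of $g_{u_0}$ is within $O(1/n)$ of $\mu_{n,z}$ in total variation. This proves (b). ∎

**Lemma 5.** Fix $k$ with $p_k>0$, and a Lipschitz function $f$ from the Riemann sphere to $\mathbb R$. The following are negligible, the second for $k\ge1$:
$$\frac1{n_k}\sum_{x:\,d_x=k}f(G_{xx})-\int f\,dT_{k,z}\mu_{n,z}, \tag{10}$$
$$\frac1{kn_k}\sum_{h:\,d_{v(h)}=k}f(g_h)-\int f\,dT_{k-1,z}\mu_{n,z}. \tag{11}$$

**Proof.** Inversion is an isometry of the sphere, so $|f(1/w)-f(1/w')|\le C\min(1,|w-w'|)$. Hence $\mu\mapsto\int f\,dT_{j,z}\mu$ is Lipschitz for $W$, uniformly in $z$.

The square of (11) is the average of $U_hU_{h'}$ over pairs $h,h'$, where
$$U_h=f(g_h)-\int f\,dT_{k-1,z}\mu_{n,z}.$$
These variables are bounded, and pairs at the same vertex contribute $O(1/n)$.

For any other pair, apply Lemma 4 with $S=\{v(h),v(h')\}$ and $\mathfrak m$ empty. The conditioning event has probability $1-O(1/n)$. By (b) and (c), up to a negligible error,
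$$U_h=f\bigg(\frac1{V_{v(h)}-z-\sum_{i:\,v(h_i)=v(h),\ h_i\ne h}a_i}\bigg)-\int f\,dT_{k-1,z}\mu^\circ,$$
and likewise for $h'$. By (a), these two expressions are independent and centred given $\mathcal F$. So $|\mathbb E\,U_hU_{h'}|\le CK^{-c}$, and (11) is negligible. The same argument with $J=\varnothing$ proves (10). ∎

## 6. Proof of the local law

**Proposition 6.** Under the hypotheses of Theorem 2, $W(\mu_{n,E+i\eta_n},\gamma_E)\to0$ in probability.

We descend from a slowly vanishing scale to $\eta_n$. At each scale the empirical law is close either to $\gamma_E$ or to a real solution, and halving $\eta$ cannot move it from the first alternative to the second.

**Proof.** *The scales.* By (F1), (F2) and a diagonal argument, there is a deterministic sequence $\eta_n^*\to0$, with $\eta_n^*\ge\eta_n$, such that
$$W(\mu_{n,E+i\eta_n^*},\gamma_E)\to0\quad\text{in probability.} \tag{12}$$
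Let $\mathcal S_n$ consist of $\eta_n^*$ and of all numbers $2^j\eta_n<\eta_n^*$ with $j\ge0$. For every $c>0$,
$$\sum_{\eta\in\mathcal S_n}(n\eta)^{-c}\le C_c\,(n\eta_n)^{-c}\to0 .$$
So for each $k$ and $f$, the errors (10) and (11) tend to zero in probability *uniformly over* $\eta\in\mathcal S_n$.

*Compactness.* Put
$$Z_n=\frac1\ell\sum_h\sup_{\eta>0}|g_h(E+i\eta)|^{1/2}+\sup_{\eta>0}\frac1n\sum_xd_x\operatorname{Im}G_{xx}(E+i\eta).$$
By (F3), the first term has bounded expectation. The second is tame, by (F3) applied to a measure of mass $\ell/n$. Thus $(Z_n)$ is tight.

Realize all the graphs on one probability space, with a common $E$. From any subsequence, extract a further one along which the following hold almost surely:

* the convergence (12);
* the uniform convergence to zero of (10) and (11), for all $k$ with $p_k>0$ and all $f$ in a countable family of Lipschitz functions that is dense in the continuous functions on the sphere.

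Fix such an outcome and an integer $\Lambda$. Consider only the indices $n$ with $Z_n\le\Lambda$, and suppose that there are infinitely many. We show that $\mu_{n,E+i\eta_n}\to\gamma_E$ along them. This gives
$$\mathbf 1\{Z_n\le\Lambda\}\,W(\mu_{n,E+i\eta_n},\gamma_E)\to0$$
almost surely along the subsequence. Tightness of $Z_n$ then proves the proposition.

*Limit points.* The laws $\mu_{n,E+i\eta}$ satisfy $\int|a|^{1/2}d\mu_{n,E+i\eta}\le\Lambda$, so they are tight on $\overline{\mathbb H}$. Let $\mu$ be a limit of $\mu_{n,z_n}$ along a subsequence, where $\operatorname{Re}z_n=E$ and $\operatorname{Im}z_n\in\mathcal S_n$. Then $T_{k,z_n}\mu_{n,z_n}\to T_{k,E}\mu$ weakly on the sphere.

The weights $kn_k/\ell$ converge in $\ell^1$ to $\hat p_{k-1}$. So (11) shows that $\mu$ solves (3).

By (10), the empirical law of $G_{xx}(z_n)$ over vertices of degree $k$ tends to $T_{k,E}\mu$ whenever $p_k>0$. The function $\operatorname{Im}$, with $\operatorname{Im}\infty=0$, is nonnegative and lower semicontinuous on $\overline{\mathbb H}\cup\{\infty\}$. By Fatou's lemma, $\mathcal V_E(\mu)\le\Lambda$.

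By (12), $\gamma_E$ is one of these limit points, and it is non-real by (F2). Theorem 3 therefore gives:
$$\text{every limit point equals }\gamma_E\text{ or is supported on }\mathbb R. \tag{13}$$

*No jump.* Define the weakly continuous functional
$$q(\mu)=\int\frac{2\operatorname{Im}a}{1+|a|^2}\,d\mu(a),\qquad q_*=q(\gamma_E)>0 .$$
On $\mathbb H$ the integrand equals $1/\cosh\operatorname{dist}(a,i)$, where dist is the hyperbolic distance.

Each $g_h$ is a holomorphic self-map of $\mathbb H$. By the Schwarz–Pick lemma, changing $\eta$ by a factor of at most $2$ moves $g_h(E+i\eta)$ by hyperbolic distance at most $\log2$. Since $\cosh(s+t)\le e^{|t|}\cosh s$, the values of $q(\mu_{n,E+i\eta})$ at consecutive scales in $\mathcal S_n$ differ by a factor of at most $2$.

Suppose that $\mu_{n,E+i\eta_n}$ does not tend to $\gamma_E$. By (13), along a subsequence, $q$ tends to $0$ at the bottom scale. By (12), it tends to $q_*$ at the top scale. So for large $n$ in that subsequence, some scale has $q\in[q_*/4,q_*/2]$. A limit point of the laws at these scales contradicts (13). ∎

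**Proof of Theorem 2.** Put $z=E+i\eta_n$. Choose two independent uniform vertices. Let $S$ be the union of their balls of radius $r$, and let $\mathfrak m$ be the set of pairs inside $S$. Given the two roots, conditioning on $(S,\mathfrak m)$ is exactly the conditioning in Lemma 4.

The isomorphism type of the two balls, including their outgoing half-edges, converges in law to that of two disjoint independent balls of $\mathcal T$. Up to an arbitrarily small probability, we may therefore restrict to finitely many types, each having positive limiting probability.

By Lemma 4(a), (b) and Proposition 6, we can couple the $a_i$ with variables $\Gamma_i$ so that $a_i-\Gamma_i\to0$ in probability. Here the $\Gamma_i$ are i.i.d. with law $\gamma_E$, given $E$, the balls and their potentials. Consider the matrix
$$H_S-E-\sum_i\Gamma_i\,|v(h_i)\rangle\langle v(h_i)|. \tag{14}$$

Apply Schur's formula on two independent trees and let $\eta\downarrow0$. All boundary values are finite by (F2). Hence (14) is almost surely invertible. Jointly with the balls and potentials, its inverse is distributed as the restriction of the two tree Green functions at $E+i0$.

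By Lemma 4(c) with $J=\varnothing$, and by continuity of inversion, $G(z)|_{S\times S}$ differs from the inverse of (14) by $o(1)$ in probability. So, jointly with the same variable $E$, the two decorated balls converge to two copies of $\mathbf B_r^{\mathcal T}(E+i0)$ that are independent given $E$. Expanding the square now shows that the difference in Theorem 2 tends to zero in $L^2$. ∎

## 7. From the local law to eigenvectors

We use the identity
$$\int_{\mathbb R}\min\Big(\frac{w\eta}{t^2},L\Big)\,dt=4\sqrt{w\eta L}\qquad(w\ge0,\ L>0). \tag{15}$$
It implies
$$\int\min(\operatorname{Im}G_{xx}(E+i\eta),1)\,dE\le4\sqrt\eta\sum_k|\psi_k(x)|\le4\sqrt{n\eta}.$$
This shows that Theorem 2 fails when $n\eta_n\to0$.

**Proof of Theorem 1(a).** It suffices to show that for every sequence $M_n\to\infty$, with probability tending to one, every eigenbasis satisfies $\sigma_{n,M_n}(I)\ge\sigma_{\rm ac}(I)-\varepsilon$. Indeed, if (a) failed, we could choose $n_1<n_2<\cdots$ such that it fails for $M=j$ at $n=n_j$. This would contradict the claim.

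We may assume $\sigma_{\rm ac}(I)>0$. Choose $\eta=\eta_n\to0$ with $n\eta\to\infty$ and $n\eta/M_n\to0$. Fix $L>0$. Fix also a bounded Borel set $B\subset\mathcal A\cap I$ of positive measure, at distance at least $\delta>0$ from the complement of $I$.

For a vertex $x$, split
$$\operatorname{Im}G_{xx}(E+i\eta)=\sum_k\frac{\eta\,\psi_k(x)^2}{(\lambda_k-E)^2+\eta^2}$$
into three groups of terms. The function $\min(\cdot,L)$ is subadditive, so we may bound their contributions to $\int_B\min(\operatorname{Im}G_{xx},L)\,dE$ separately.

1. Terms with $\lambda_k\notin I$ contribute at most $2\eta/\delta$.
2. Terms with $\lambda_k\in I$ and $\psi_k(x)^2\le M_n/n$ contribute at most $\pi$ times the sum of their weights $\psi_k(x)^2$.
3. For the remaining terms, $|\psi_k(x)|\le\psi_k(x)^2\sqrt{n/M_n}$. By (15) and $\sum_k\psi_k(x)^2=1$, they contribute at most $4\sqrt{Ln\eta/M_n}$.

Averaging over $x$ gives, for every eigenbasis,
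$$\pi\,\sigma_{n,M_n}(I)\ge\int_B\frac1n\sum_x\min\big(\operatorname{Im}G_{xx}(E+i\eta),L\big)\,dE-\frac{2\eta}\delta-4\sqrt{\frac{Ln\eta}{M_n}} .$$
The right side does not depend on the eigenbasis. By Theorem 2 with $r=0$, and by bounded convergence, it tends in probability to
$$\int_B\mathbb E\min\big(\operatorname{Im}G^{\mathcal T}_{oo}(E+i0),L\big)\,dE .$$
As $L\to\infty$ and $B$ exhausts $\mathcal A\cap\operatorname{int}I$, this increases to $\pi\sigma_{\rm ac}(I)$. ∎

**Proof of Theorem 1(b).** Let $\|\nu\|_\infty$ be the bound on the density of $\nu$. Integrating first over $V_o$ gives the usual Wegner bound:
$$\mathbb E\operatorname{Im}G^{\mathcal T}_{oo}(z)=\mathbb E\int\operatorname{Im}\frac1{v-z-\sum_i\Gamma_i(z)}\,\nu(dv)\le\pi\|\nu\|_\infty. \tag{16}$$
The bound already holds for the inner integral. In particular, $\sigma$ is absolutely continuous.

Fix a measurable choice of eigenbasis, let $x$ be a uniform vertex, and put
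$$\chi_n=\sum_k\psi_k(x)^2\,\mathbf 1\{\psi_k(x)^2\le M/n\}\,\delta_{\lambda_k}.$$
Then $\mathbb E\chi_n(I)=\mathbb E\sigma_{n,M}(I)$. The measure $\chi_n$ is dominated both by the spectral measure at $x$ and by $M\sigma_n$.

By (F1), these three random measures are jointly tight. In any joint subsequential limit in law, the limit $\chi$ of $\chi_n$ satisfies $\chi\le\tau_o$ and $\chi\le M\sigma$. The second inequality makes $\chi$ absolutely continuous, so the first gives $\chi\le\tau_o^{\rm ac}$. Along that subsequence,
$$\limsup\mathbb E\chi_n(I)\le\mathbb E\chi(\bar I)\le\sigma_{\rm ac}(I).\qquad∎$$

**Proof of Corollary A.** We first check that $\sigma(\bar I)=\sigma_{\rm ac}(I)$. Under the second hypothesis this is immediate.

Under the first hypothesis, take $E\in\mathcal A$. Passing to the limit in the tree recursion shows that $\gamma_E$ is a non-real solution of (3). Step 1 in the proof of Theorem 3, with $\varphi(t)=t^{d-1}$, gives $\gamma_E(\mathbb H)=1$. The inner integral in (16) is bounded, and it is a continuous function of $z+\sum_i\Gamma_i\in\mathbb H$. By dominated convergence,
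$$\mathbb E\operatorname{Im}G^{\mathcal T}_{oo}(E+i\eta)\to\pi\rho(E)\qquad(\eta\downarrow0).$$
So the absolutely continuous measure $\sigma$ has density $\rho$ almost everywhere on $\mathcal A$. This gives $\sigma(\bar I)=\sigma_{\rm ac}(I)$.

Now (F1) and Theorem 1(a) give, with an error tending to zero in probability,
$$\frac1n\sum_{\lambda_k\in I}\big(1-w_{M_n}(\psi_k)\big)=\sigma_n(I)-\sigma_{n,M_n}(I)\le\sigma(\bar I)-\sigma_{\rm ac}(I)+o(1)=o(1).$$
Markov's inequality over $k$ finishes the proof. ∎

**Proof of Corollary B.** Arras and Bordenave [AB, Theorem 1] prove that $\mathbb E\,\tau_o^{\rm ac}(\mathbb R)\to1$ as $c\to\infty$, for the adjacency operator of the Poisson$(c)$ Galton–Watson tree. Choose $c_0$ so that $\sigma_{\rm ac}(\mathbb R)\ge1-\varepsilon^2/2$ for all $c\ge c_0$.

Apply Theorem 1(a) with $I=\mathbb R$ and with $\varepsilon^2/2$ in place of $\varepsilon$. With probability at least $1-\varepsilon$, every eigenbasis then satisfies $\frac1n\sum_k(1-w_M(\psi_k))\le\varepsilon^2$. So at most $\varepsilon n$ of its vectors have $w_M<1-\varepsilon$. ∎
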